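\documentclass[12pt]{amsart}
\usepackage[scale=.86]{geometry}
\usepackage{amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\title[Planar logistic super-Brownian motion]{Super-Brownian motion with competition in the plane:\\ duality and renormalisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct a branching population in the continuous plane with purely local quadratic competition, that is, a solution of $\partial_tX=\Delta X+\theta X-\wick{X^2}+\sqrt{2X}\,\dot W$. This is the two-dimensional version of the logistic SPDE of Mueller and Tribe, and the Langevin equation of directed percolation. The states of the process are singular measures, and their square has to be renormalised. We show that logistic Feller diffusions on $\eps\Z^2$ converge to a Markov process once their growth rate is raised by $\frac1{2\pi}\log\frac1\eps$ plus a constant. The limit is self-dual and is the unique solution of a renormalised martingale problem. It enters from infinity at speed $1/t$, and it has a phase transition between extinction and survival at a finite value of $\theta$. We deduce that on $\Z^2$, with weak competition $g$, the critical growth rate is $\frac g{4\pi}\log\frac1g+O(g)$. The main tool is an approximate Laplace duality between systems living on two different lattices.
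\end{abstract}
\maketitle

\section{Introduction}

A branching population either dies out or grows without bound. The simplest way to regulate it is to let individuals compete in pairs. For Feller's branching diffusion this gives
\begin{equation}\label{feller}
\dd Z_t=\sigma\sqrt{Z_t}\,\dd B_t+\gamma Z_t\,\dd t-\frac c2Z_t^2\,\dd t ,
\end{equation}
the basic example of the logistic branching processes of Lambert \cite{Lambert}. Foucart \cite{Foucart} showed that these processes satisfy a Laplace duality $\E_z[e^{-xZ_t}]=\E_x[e^{-zU_t}]$, in which competition for $Z$ becomes branching noise for a diffusion $U$. He used it to classify the boundary $\infty$, and also to construct a process, as a limit of simpler ones, beyond the time at which its equation ceases to make sense. See \cite{Foucart2,FR} for further developments.

A single colony following \eqref{feller} always becomes extinct. A lasting balance between reproduction and competition requires space, and leads to the equation
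\begin{equation}\label{spde}
\partial_tX=\Delta X+\theta X-X^2+\sqrt{2X}\,\dot W,\qquad x\in\R^d,
\end{equation}
where $\dot W$ is a space-time white noise. In physics, \eqref{spde} is the Langevin form of Reggeon field theory, the continuum description of directed percolation \cite{CS,Janssen}.

Let us recall what is known. For $d=1$, Mueller and Tribe proved that \eqref{spde} has a phase transition in $\theta$ \cite{MT94} and that it is the limit of long-range contact processes \cite{MT95}. Horridge and Tribe \cite{HT} studied its equilibria by self-duality. Duality now handles very irregular drifts in related equations \cite{BMS,KT}, still on the line. When $\R^d$ is replaced by $\Z^d$, survival for large growth rates is due to Etheridge \cite{Etheridge}, while extinction for small ones, self-duality and entrance from infinity are due to Hutzenthaler and Wakolbinger \cite{HW}.

In $\R^d$ with $d\geq2$, the process without competition is super-Brownian motion. Its states are singular measures \cite{DH}, so the term $X^2$ has no meaning. The literature avoids this difficulty in three ways. One can give the competition a positive range \cite{Etheridge}. One can keep it local but let it act only between two different species, as do Evans and Perkins \cite{EP94,EP98} and Mytnik \cite{Mytnik}. Or one can work on a scale at which it averages to a constant death rate: Durrett and Perkins \cite{DP} showed in this way that rescaled contact processes converge to ordinary super-Brownian motion when $d\ge2$. To our knowledge, the following question has remained open. \textit{Can a single branching population in the continuous plane be regulated by purely local competition?}

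We show that it can. A typical individual is surrounded by close relatives, and on a lattice of mesh $\eps$ they kill it at a rate of about $\frac1{2\pi}\log\frac1\eps$. If the growth rate compensates for this loss, the lattice systems converge. The competition that remains is nonlinear: it brings the population down from infinity and, for large $\theta$, holds it in equilibrium. The limit solves \eqref{spde} with $X^2$ replaced by a renormalised square, and it satisfies
\[
(\star)\qquad \E_\psi\big[e^{-\la X_t,\varphi\ra}\big]=\E_\varphi\big[e^{-\la X_t,\psi\ra}\big].
\]

Since the noise coefficient is the square root of a singular measure, the pathwise theories of singular SPDEs do not apply. As in \cite{Foucart}, we use duality to construct the process. We run a system of mesh $\eps$ against an independent system of mesh $\delta\ge\eps$, and pair them through a mollifier. The competition of each system is matched by the noise of the other up to a divergent counterterm, and the two counterterms cancel. The error is a power of $\delta$ times moments of the two systems, and competition keeps these moments below a power of $\log\frac1\eps$. The Laplace functionals therefore form a Cauchy family. Estimates uniform in the mesh are not needed for this argument; they come out of it.

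Several ideas are borrowed. Mollified duality functions for colliding superprocesses were used by Mytnik \cite{Mytnik}. Playing a polynomial rate against a logarithmic bound goes back to Nelson \cite{Nelson} and Varadhan \cite{Varadhan}. Quadratic functionals of super-Brownian motion without interaction were renormalised by Rosen \cite{Rosen}, among others. Lemma \ref{replace} and condition (M2) below are analogues of the second-order Boltzmann--Gibbs principle and the energy condition of Gon\c calves and Jara \cite{GJ}. A logarithmic shift of the critical value in dimension two is known for the contact process \cite{BDS,DP}. Our proof of survival is a block construction, as in \cite{MT94,Etheridge}.

Section \ref{prelim} introduces the lattice systems and the martingale problem, and Section \ref{results} contains the statements. The renormalised square is studied on a fixed lattice in Section \ref{lattice}, and two lattices are compared in Section \ref{twomeshes}. We construct and characterise the limit in Section \ref{limit}, start it from infinity in Section \ref{entrance}, and prove the phase transition in Section \ref{longterm}. The Appendix collects the random walk estimates.

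\section{Preliminaries}\label{prelim}

\noindent\textbf{Notation.} We write $\la\mu,f\ra=\int f\,\dd\mu$ and $|\mu|=\la\mu,1\ra$. A non-negative function on $\R^2$ is identified with the measure of which it is the density. The norm of $L^p(\P)$ is $\|\cdot\|_p$, that of $L^p(\R^2)$ is $\|\cdot\|_{L^p}$, and $H^s$ is the usual Sobolev space. We denote by $\cT$ the set of non-negative Lipschitz functions with compact support. Let $w(x)=(1+|x|^2)^{-1}$. Our state space is
\[
\cS:=\{\mu\text{ non-negative Radon measure on }\R^2:\ w\mu\in H^{-\alpha}\text{ for all }\alpha>0\},
\]
with the topology of the norms $\|w\mu\|_{H^{-\alpha}}$. It is a Polish space, it contains the bounded non-negative functions, and $\cT$ is dense in it. The map $\mu\mapsto\la\mu,w^2\ra$ is finite and continuous on $\cS$.

\subsection{Logistic Feller diffusions on a lattice}
Let $\eps\in(0,\frac12]$. A function on $\eps\Z^2$ is viewed as a function on $\R^2$ that is constant on the cells $x+[-\frac\eps2,\frac\eps2)^2$. If it is non-negative and integrable against $w^2$, we call it an \emph{$\eps$-configuration}. Let $\Pi_\eps$ denote averaging over each cell, and set $\Delta_\eps f(x)=\eps^{-2}\sum_{e\in\Z^2,|e|=1}(f(x+\eps e)-f(x))$. With $\gamma_{\mathrm E}$ Euler's constant and $\theta\in\R$, put
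\[
C_\eps:=\frac1{2\pi}\Big(\log\frac1\eps+\gamma_{\mathrm E}+\frac32\log2\Big),\qquad r:=\theta+C_\eps .
\]
Let $D$ be $\R^2$ or an open square with sides parallel to the axes. The \emph{$\eps$-system in $D$}, written $X^\eps$ or $X$, is the solution of
\begin{equation}\label{system}
\dd X_t(x)=\big(\Delta_\eps X_t(x)+rX_t(x)-X_t(x)^2\big)\dd t+\eps^{-1}\sqrt{2X_t(x)}\,\dd B_t(x),\qquad x\in\eps\Z^2\cap D,
\end{equation}
with $X_t=0$ at the other sites. The $B(x)$ are independent Brownian motions. Unless a square is mentioned, $D=\R^2$. Starting from a function $\psi$ means that $X_0=\Pi_\eps\psi$ at the sites of $D$.

We use the following facts from \cite[Proposition 2.1 and its proof, Lemma 3.3, Theorem 3]{HW}. Equation \eqref{system} has a unique non-negative strong solution from any $\eps$-configuration. For given Brownian motions it is non-decreasing in $X_0$, $\theta$ and $D$, and the planar system is the increasing limit of the systems in squares. Finally, it is self-dual:
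\begin{equation}\label{selfdual}
U^\eps_t(\psi,\varphi):=\E_\psi\big[e^{-\la X^\eps_t,\varphi\ra}\big]=U^\eps_t(\varphi,\psi).
\end{equation}
In a square, \eqref{selfdual} holds because all moments are finite and the generator maps $\xi\mapsto e^{-\la\xi,\zeta\ra}$ to $(\la\xi^2,\zeta\ra+\la\xi,\zeta^2\ra-\la\Delta_\eps\xi+r\xi,\zeta\ra)e^{-\la\xi,\zeta\ra}$, which is symmetric in $\xi$ and $\zeta$.

Set $W^\eps(\xi):=\xi^2-C_\eps\xi$. For bounded $f$ with compact support,
\begin{equation}\label{semimart}
\dd\la X_t,f\ra=\big(\la X_t,\Delta_\eps f+\theta f\ra-\la W^\eps(X_t),f\ra-\la F_t,f\ra\big)\dd t+\dd M_t(f),
\end{equation}
where $M(f)$ is a martingale with bracket $2\int_0^t\la X_s,(\Pi_\eps f)^2\ra\dd s$. The outgoing flux $F_t\geq0$ equals $\Delta_\eps X_t$ at the sites outside $D$ and vanishes at the sites of $D$.

Let $P_s=e^{s\Delta_\eps}\Pi_\eps$, let $p_s(x,z)$ be its kernel with respect to Lebesgue measure, and put $\ell_s=\eps+\sqrt s$. We check in the Appendix that
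\begin{equation}\label{kernel}
p_s(x,z)\leq C\ell_s^{-2}e^{-|x-z|/\ell_s},\qquad \|p_s(x,\cdot)-p_s(x',\cdot)\|_{L^1}\leq C\,\frac{|x-x'|+\eps}{\sqrt s}.
\end{equation}
Note that $\int_0^1\ell_s^{-2}\dd s\leq C\log\frac1\eps$. For bounded $f\geq0$, the process $S_u=e^{r^+(t-u)}\la X_u,P_{t-u}f\ra$, $u\le t$, has a non-positive drift, and
\begin{equation}\label{bracket}
\dd\la S\ra_u\leq2e^{r^+(t-u)}\|P_{t-u}f\|_{L^\infty}S_u\,\dd u .
\end{equation}
Dropping the competition in this way gives
\begin{equation}\label{free}
\E_\xi\la X_t,f\ra\leq e^{rt}\la\xi,P_tf\ra,\qquad
\E_\xi\la X_t,f\ra^2\leq e^{2r^+t}\la\xi,P_tf\ra\Big(\la\xi,P_tf\ra+2\int_0^t\|P_sf\|_{L^\infty}\dd s\Big).
\end{equation}
These bounds apply to $X_t(x)=\la X_t,p_0(x,\cdot)\ra$. If $X_0$ is a constant $A$, then $m(t)=\E_AX_t(x)$ does not depend on $x$ and satisfies $m'\leq rm-m^2$. Hence
\begin{equation}\label{mean}
\E_AX_t(x)\leq r^++1/t .
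\end{equation}

\subsection{The renormalised martingale problem}
Fix a smooth even probability density $\rho$ supported in the unit ball, and let $\rho_\eta=\eta^{-2}\rho(\cdot/\eta)$. Throughout, $\eta\in(0,\frac14]$. For a Radon measure $\mu$, define
\[
W_\eta(\mu):=(\rho_\eta*\mu)^2-c_\eta\,\rho_\eta*\mu,\qquad
c_\eta:=\frac1{2\pi}\iint\rho_\eta(x)\rho_\eta(x')\log\frac1{|x-x'|}\,\dd x\,\dd x'.
\]
Let $\psi\geq0$ be bounded and Lipschitz. A vaguely continuous process $X$ of Radon measures with $X_0=\psi$ is a solution of \textbf{(MP)} if, for every $T$, the following three conditions hold on $[0,T]$.
\begin{itemize}
\item[(M1)] For each $p$ there are $C,K$ such that $\|X_t(B(x,\eta))\|_p\leq C\eta^2\log^K(1/\eta)$ for all $t,x,\eta$.
\item[(M2)] There are $C,a>0$ such that $\|\la W_\eta(X_t)-W_{\eta'}(X_t),f\ra\|_2\leq C\eta^a\|f\|_{L^2}$ whenever $\eta'\leq\eta\leq t$ and $f$ is supported in a ball of radius one.
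\end{itemize}
For $t>0$, these two conditions define $\la\wick{X_t^2},f\ra:=\lim_{\eta\to0}\la W_\eta(X_t),f\ra$ in $L^2(\P)$, with norm at most $C\log^K(2+1/t)\|f\|_{L^2}$. By linearity the definition extends to all $f\in L^2$ with compact support.
\begin{itemize}
\item[(M3)] For $f\in C_c^\infty(\R^2)$, the process
\[
\la X_t,f\ra-\la\psi,f\ra-\int_0^t\big(\la X_s,\Delta f+\theta f\ra-\la\wick{X_s^2},f\ra\big)\dd s
\]
is a martingale with bracket $2\int_0^t\la X_s,f^2\ra\dd s$.
\end{itemize}

\section{Main results}\label{results}

\begin{theorem}[Scaling limit and duality]\label{thlimit}
Let $\theta\in\R$. There is a Markov process $(X_t,t\geq0)$ on $\cS$, whose semigroup $(Q_t)$ maps $C_b(\cS)$ into itself, with the following property. If $\eps\to0$ and the deterministic configurations $X_0^\eps$ converge to $\mu$ in $\cS$, then the finite-dimensional distributions of $X^\eps$ converge, in $\cS$, to those of $X$ started from $\mu$. The duality $(\star)$ holds for all $\varphi\in\cT$ and all bounded Lipschitz $\psi\geq0$.
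\end{theorem}

We call $X$ the \emph{planar logistic super-Brownian motion}.

\begin{theorem}[Renormalised equation]\label{thmp}
Let $\psi\geq0$ be bounded and Lipschitz. The problem \textbf{(MP)} has a solution, which is unique in law. The $\eps$-systems started from $\psi$ converge weakly to it in the space of vaguely continuous paths.
\end{theorem}

\begin{remark}
The solution is thus a version of the process of Theorem \ref{thlimit}. In particular, its law does not depend on $\rho$.
\end{remark}

\begin{theorem}[Infinity as entrance boundary]\label{thentrance}
For $t>0$, the law of $X_t$ started from the constant density $A$ converges, as $A\to\infty$, to a probability measure $\nu_t$ on $\cS$. One has $\nu_tQ_s=\nu_{t+s}$ and
\begin{equation}\label{entrancedual}
\int e^{-\la\mu,\varphi\ra}\nu_t(\dd\mu)=\P_\varphi(X_t=0),\qquad\varphi\in\cT .
\end{equation}
Moreover:
\begin{itemize}
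\item[i)] $\nu_t$ is translation invariant and stochastically dominates $Q_t(\mu,\cdot)$ for every $\mu\in\cS$;
\item[ii)] if $X_t$ has law $\nu_t$, then $tX_t$ converges vaguely in probability to Lebesgue measure as $t\to0$;
\item[iii)] $\nu_t$ and all the laws $Q_t(\mu,\cdot)$ are carried by measures singular with respect to Lebesgue measure.
\end{itemize}
\end{theorem}

\begin{theorem}[Phase transition]\label{thphase}
As $t\to\infty$, $\nu_t$ converges to a stationary law $\nu_\infty$. There is $\theta_c\in(-\infty,\infty)$ such that, for every non-zero $\varphi\in\cT$:
\begin{itemize}
\item[1)] if $\theta<\theta_c$, then $\lim_{t\to\infty}\P_\varphi(X_t\neq0)=0$ and $\nu_\infty=\delta_0$;
\item[2)] if $\theta>\theta_c$, then $\lim_{t\to\infty}\P_\varphi(X_t\neq0)>0$ and $\nu_\infty\neq\delta_0$.
\end{itemize}
\end{theorem}

The proof of Theorem \ref{thphase} is uniform in the mesh, so it also locates the transition of the lattice model of \cite{Etheridge,HW}. Consider copies of \eqref{feller} coupled by migration on $\Z^2$:
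\[
\dd Z_t(i)=\Big(\sum_{|j-i|=1}\big(Z_t(j)-Z_t(i)\big)+\gamma Z_t(i)-\frac c2Z_t(i)^2\Big)\dd t+\sigma\sqrt{Z_t(i)}\,\dd B_t(i).
\]
Let $\gamma_c$ be the infimum of the $\gamma$ for which a finitely supported population can survive forever.

\begin{corollary}[Critical growth rate under weak competition]\label{corcrit}
As $g:=c\sigma^2/4$ tends to $0$,
\[
\gamma_c=\frac g{4\pi}\log\frac1g+O(g).
\]
\end{corollary}

\begin{remark}
The extinction criterion of \cite[Theorem 1]{HW} gives a lower bound on $\gamma_c$ of order $g$. We do not treat the case $\theta=\theta_c$, nor branching mechanisms with jumps. Dimension three, where the counterterm is of order $1/\eps$, is beyond our method.
\end{remark}

\section{Lattice systems and the renormalised square}\label{lattice}

We need to keep track of a size parameter $\Lambda\geq4$. A function is \emph{$\Lambda$-regular} if it vanishes outside $D$ and both its supremum norm and its Lipschitz constant are at most $\Lambda$. A system has \emph{size $\Lambda$} if $|\theta|\leq\Lambda$, if $D$ is $\R^2$ or a square contained in $B(0,\Lambda)$, and if it starts from a $\Lambda$-regular function $\psi\ge0$. Put
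\[
L:=\Lambda+\log(1/\eps),
\]
so that $|r|\leq L$. We write $x\lesssim y$ when $x\leq CL^Ky$. In this section and the next, unless stated otherwise, the positive constants $C,K,c,a$ depend only on $\rho$ and on the order of the moments considered. They may change from line to line.

The first lemma shows that competition keeps all moments polylogarithmic in the mesh, although the growth rate diverges.

\begin{lemma}[Moments]\label{moments}
Let $|\theta|\leq\Lambda$ and $p\geq1$. For any $D$, any initial configuration and any $t>0$,
\[
\|X_t(x)\|_p\leq C(L+1/t)^2 .
\]
If $X_0\leq\Lambda$, then $\|X_t(x)\|_p\leq CL^2$ for all $t\ge0$.
\end{lemma}

\begin{proof}
We may assume that $D$ is a square and that $p\geq2$ is an integer. Let $g(z)=\exp(-\sqrt{1+|z-x|^2})$ and $V_t=\la X_t,g\ra$. We have $\Delta_\eps g\leq Cg$, and $\la X^2,g\ra\geq cV^2$ by the Cauchy--Schwarz inequality. So $V$ has drift at most $CLV-cV^2$, and $\dd\la V\ra_t\leq2V_t\dd t$. By It\^o's formula and the inequalities of Young and Jensen, $y=\E V^p$ satisfies $y'\leq CL^{p+1}-cy^{1+1/p}$. Therefore $\|V_t\|_p\leq C(L+1/t)$, whatever $V_0$ is.

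Now take $f=p_0(x,\cdot)$ in \eqref{bracket}, so that $S_t=X_t(x)$. When $t-u\leq2/L$, It\^o's formula gives $\frac{\dd}{\dd u}\E S_u^p\leq C\ell_{t-u}^{-2}\E S_u^{p-1}$. Hence, for $\tau\leq\min(t,2/L)$,
\[
\|X_t(x)\|_p\leq C\|P_\tau X_{t-\tau}(x)\|_p+CL .
\]
Choose $\tau=\min(1/L,t/2)$. Then $\ell_\tau\leq1$, so $P_\tau X_{t-\tau}(x)\leq C\tau^{-1}V_{t-\tau}$ by \eqref{kernel}, and the first bound follows. It implies the second when $t\geq2/L$. When $t<2/L$, take $\tau=t$.
\end{proof}

The next lemma replaces the microscopic square by a function of the averaged density.

\begin{lemma}[Replacement]\label{replace}
Consider a system of size $\Lambda$ and $f\in L^2$ supported in $B(0,\Lambda)$.
\begin{itemize}
\item[i)] If $\eps\leq\eta^2$ and $t\geq\eta$, then $\|\la W^\eps(X_t)-W_\eta(X_t),f\ra\|_2\lesssim\eta^{1/8}\|f\|_{L^2}$.
\item[ii)] If $\eps\leq\eta^2$, $\eta\le\frac1{16}$ and $t\geq\sqrt\eta$, then $\|\la\rho_\eta*W^\eps(X_t)-W_\eta(X_t),f\ra\|_2\lesssim\eta^{1/16}\|f\|_{L^2}$.
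\item[iii)] For all $\eps$, $\eta$ and $t\geq0$, $\|\la X_t-\rho_\eta*X_t,f\ra\|_2\lesssim\eta^{1/16}\|f\|_{L^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Fix $y\in\R^2$ and set
\[
k_s=p_s(y,\cdot),\qquad\bar k_s=P_s\big(\rho_\eta(y-\cdot)\big),\qquad v_s=k_s^2-\bar k_s^2,\qquad b_s=\int v_s(z)\,\dd z .
\]
By \eqref{kernel}, $|v_s|\leq C\ell_s^{-2}|k_s-\bar k_s|$, and thus
\begin{equation}\label{vbound}
|v_s|\leq C\ell_s^{-2}(k_s+\bar k_s),\qquad\|v_s\|_{L^1}\leq C\eta s^{-3/2}.
\end{equation}
The constants $C_\eps$ and $c_\eta$ were chosen so that (see Lemma \ref{potential})
\begin{equation}\label{constant}
2\int_0^\infty b_s\,\dd s=C_\eps-c_\eta+O(\eps/\eta).
\end{equation}
Define
\[
g_s=2\int_0^sP_{s-u}v_u\,\dd u-C_\eps k_s+c_\eta\bar k_s,\qquad
\Phi_s(\xi)=\la\xi,k_s\ra^2-\la\xi,\bar k_s\ra^2+\la\xi,g_s\ra .
\]
Then $\Phi_0(\xi)=W^\eps(\xi)(y)-W_\eta(\xi)(y)$ and $\partial_sg_s=\Delta_\eps g_s+2v_s$. Apply It\^o's formula to $\Phi_{t-u}(X_u)$ on $[t-\eta,t]$. The time derivative cancels both the migration and the It\^o correction $2\la X_u,v_{t-u}\ra$. We obtain
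\begin{equation}\label{decomp}
\Phi_0(X_t)=\Phi_\eta(X_{t-\eta})+\int_{t-\eta}^t\la rX_u-X_u^2,G_u\ra\dd u+\int_{t-\eta}^t\dd M_u(G_u)-\int_{t-\eta}^t\la F_u,G_u\ra\dd u ,
\end{equation}
where $G_u=2\la X_u,k_s\ra k_s-2\la X_u,\bar k_s\ra\bar k_s+g_s$ and $s=t-u$. The first bound in \eqref{vbound} gives $|g_s|\lesssim k_s+\bar k_s$. By Lemma \ref{moments},
\begin{equation}\label{Gbound}
\|G_u(z)\|_p\lesssim k_s(z)+\bar k_s(z).
\end{equation}
We bound the four terms of \eqref{decomp} in turn, using $\|f\|_{L^1}\lesssim\|f\|_{L^2}$.

\emph{Initial term.} Since $\|k_\eta-\bar k_\eta\|_{L^1}\leq C\eta^{1/2}$, the quadratic part of $\Phi_\eta(X_{t-\eta})$ is $\lesssim\eta^{1/2}$ in $L^2(\P)$. By \eqref{constant},
\[
g_\eta=2\int_0^\eta(P_{\eta-u}v_u-b_uk_\eta)\,\dd u-2k_\eta\int_\eta^\infty b_u\,\dd u+c_\eta(\bar k_\eta-k_\eta)+O(\eta)k_\eta .
\]
By the second bound in \eqref{vbound}, the times $u\geq\eta^{3/2}$ contribute at most $C\eta^{1/4}$ to the $L^1$ norm. For $u\leq\eta^{3/2}$, write
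\[
P_{\eta-u}v_u-b_uk_\eta=\iint v_u(z)k_u(z')\big(p_{\eta-u}(z,\cdot)-p_{\eta-u}(z',\cdot)\big)\dd z\,\dd z'.
\]
By \eqref{kernel} and \eqref{vbound}, this has $L^1$ norm at most $C\ell_u^{-2}(\eta+\ell_u)\eta^{-1/2}\leq C\ell_u^{-2}\eta^{1/4}$. Hence $\|g_\eta\|_{L^1}\lesssim\eta^{1/4}$, and $\|\Phi_\eta(X_{t-\eta})\|_2\lesssim\eta^{1/4}$.

\emph{Drift.} By \eqref{Gbound} and Lemma \ref{moments}, the second term is $\lesssim\eta$ in $L^2(\P)$.

\emph{Martingale.} This term is not small for fixed $y$, but it is small after integration against $f$. Making the dependence of $G_u$ on $y$ explicit, the second moment of the integral is
\[
2\int_{t-\eta}^t\E\Big\la X_u,\Big(\int f(y)G_u^y\,\dd y\Big)^2\Big\ra\dd u
\lesssim\int_0^\eta\big\|P_s(|f|+\rho_\eta*|f|)\big\|_{L^2}^2\dd s\le4\eta\|f\|_{L^2}^2 .
\]

\emph{Flux.} This term is present only when $D$ is a square. We may assume $\eta^{-1/4}\geq6L$, since otherwise $1\lesssim\eta$ and i) follows from Lemma \ref{moments}. The points within distance $4\eta^{1/4}$ of $\partial D$ form a set of area $\lesssim\eta^{1/4}$. By Lemma \ref{moments} and the Cauchy--Schwarz inequality, the restriction of $f$ to this set contributes $\lesssim\eta^{1/8}\|f\|_{L^2}$ to the left side of i). So we may suppose that $f$ vanishes there. The flux is supported within $2\eps$ of $\partial D$, and $\|F_u(z)\|_p\lesssim\eps^{-2}$. For the remaining points $y$ and $s\leq\eta$, \eqref{kernel} shows that $k_s+\bar k_s$ gives this support a mass at most $C\exp(-\eta^{-1/4}/2)\leq C\eps^3$. The last term of \eqref{decomp} is therefore $\lesssim\eps$. This proves i).

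ii) Omitting the argument $X_t$, write
\begin{equation}\label{three}
\rho_\eta*W^\eps-W_\eta=\rho_\eta*(W^\eps-W_{\sqrt\eta})+(\rho_\eta*W_{\sqrt\eta}-W_{\sqrt\eta})+(W_{\sqrt\eta}-W_\eta).
\end{equation}
Part i) bounds the first and last terms. The middle one is pointwise $\lesssim\eta^{1/2}$ in $L^2(\P)$, because $\|\nabla W_{\sqrt\eta}(y)\|_2\lesssim\eta^{-1/2}$.

iii) Suppose first that $\eta<\eps^2$. Then $X_t-\rho_\eta*X_t$ vanishes except within distance $\eta$ of the cell boundaries. In $B(0,\Lambda)$ this region has area $\lesssim\eta/\eps\leq\eta^{1/2}$, and Lemma \ref{moments} suffices.

Otherwise put $\tau=\eta+\eps\leq2\eta^{1/2}$, and repeat the proof of i) on $[(t-\tau)^+,t]$ with $\Phi_s(\xi)=\la\xi,k_s-\bar k_s\ra$ and $G_u=k_s-\bar k_s$. The initial term is $\lesssim\tau^{1/2}$. This follows from \eqref{kernel} if $t\geq\tau$, and from $|P_tX_0-\psi|\lesssim\ell_t$ if $t<\tau$. The other three terms are bounded as before, with $\tau$ in place of $\eta$. The total is $\lesssim\tau^{1/8}\|f\|_{L^2}$.
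\end{proof}

\section{Duality between two meshes}\label{twomeshes}

We shall often use the following \emph{chaining} remark. Suppose that $|q^\eps-q^\delta|\lesssim\delta^{2a}$ whenever $\delta^2\leq\eps\leq\delta\le\frac12$. Summing along $\delta,\delta^2,\delta^4,\dots$ gives $|q^\eps-q^\delta|\leq C\Lambda^K\delta^a$ for all $\eps\leq\delta$. In this last bound $\log\frac1\eps$ no longer appears.

\subsection{Comparison of Laplace functionals}

\begin{lemma}[Duality lemma]\label{duality}
Consider the $\eps$-system and the $\delta$-system with the same $\theta$, $D$ and $\psi$, of size $\Lambda$. Let $\varphi\geq0$ be $\Lambda$-regular and supported in $B(0,\Lambda)$. For $t\leq\Lambda$ and $\eps\leq\delta\leq\frac12$,
\begin{equation}\label{cauchy}
|U_t^\eps(\psi,\varphi)-U_t^\delta(\psi,\varphi)|\leq C\Lambda^K\delta^a .
\end{equation}
\end{lemma}

\begin{proof}
By chaining we may assume $\eps\geq\delta^2$. We may also assume that $\eta:=\delta^{1/4}$ is at most $\frac1{16}$. In this proof $L=\Lambda+\log\frac1\delta$. Let $X$ be the $\eps$-system. Let $Y$ be an independent $\delta$-system started from $\varphi$ in a square $D'$. We take $D'=D$ if $D$ is a square, and $D'=(-3L^2,3L^2)^2$ if $D=\R^2$. Both systems have size $6L^2$, so Lemmas \ref{moments} and \ref{replace} apply with an unchanged meaning of $\lesssim$. We prove that
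\begin{equation}\label{approxdual}
\big|\E e^{-\la X_t,\varphi\ra}-\E e^{-\la Y_t,\psi\ra}\big|\lesssim\eta^{1/16}.
\end{equation}
The second expectation does not depend on $\eps\in[\delta^2,\delta]$, so this implies the lemma.

Write $\bar X=\rho_\eta*X$, $\bar Y=\rho_\eta*Y$ and $H(X,Y)=e^{-\la X,\bar Y\ra}=e^{-\la\bar X,Y\ra}$. We have $|\bar X_0-\psi|+|\bar Y_0-\varphi|\lesssim\eta$. Up to an error $\lesssim\eta$, the difference in \eqref{approxdual} is thus $\E H(X_t,Y_0)-\E H(X_0,Y_t)$. By \eqref{semimart}, the generator of $X$ multiplies $H$ by
\[
-\la X,\Delta_\eps\bar Y+\theta\bar Y\ra+\la W^\eps(X),\bar Y\ra+\la F^X,\bar Y\ra+\la X,(\Pi_\eps\bar Y)^2\ra ,
\]
and there is a symmetric formula for $Y$. Now
\[
\la X,\bar Y^2\ra-\la Y,\bar X^2\ra=\la X,W_\eta(Y)\ra-\la Y,W_\eta(X)\ra ,
\]
because the counterterms $c_\eta\la X,\bar Y\ra$ and $c_\eta\la Y,\bar X\ra$ are equal. The function $(s,u)\mapsto\E H(X_s,Y_u)$ is $C^1$ by Lemma \ref{moments}. Therefore
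\begin{equation}\label{interpolation}
\E H(X_t,Y_0)-\E H(X_0,Y_t)=\int_0^t\E\big[(H\cdot(\Sigma_1+\Sigma_2+\Sigma_3))(X_s,Y_{t-s})\big]\dd s ,
\end{equation}
where
\begin{align*}
\Sigma_1&=\la\rho_\eta*W^\eps(X)-W_\eta(X),Y\ra-\la\rho_\eta*W^\delta(Y)-W_\eta(Y),X\ra,\\
\Sigma_2&=\la Y,(\Delta_\delta-\Delta_\eps)\bar X\ra+\la X,(\Pi_\eps\bar Y)^2-\bar Y^2\ra-\la Y,(\Pi_\delta\bar X)^2-\bar X^2\ra,\\
\Sigma_3&=\la F^X,\bar Y\ra-\la F^Y,\bar X\ra .
\end{align*}
As $0\le H\leq1$, it is enough to bound $\int_0^t\E|\Sigma_i|\,\dd s$.

For the first term of $\Sigma_1$, condition on $Y$ and use Lemma \ref{replace}-ii) with $f=Y_{t-s}$. The expectation of its absolute value is $\lesssim\eta^{1/16}$ for $s\geq\sqrt\eta$. For smaller $s$ it is $\lesssim1$ by Lemma \ref{moments}. The second term is handled in the same way, with $f$ the restriction of $X_s$ to $B(0,6L^2)$.

The derivatives of order $j$ of $\bar X$ and $\bar Y$ are pointwise $\lesssim\eta^{-j}$ in every $L^p(\P)$. Taylor's formula gives $\E|\Sigma_2|\lesssim\delta^2\eta^{-4}+\delta\eta^{-1}\lesssim\eta$.

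It remains to bound $\Sigma_3$. Suppose that $D=\R^2$, so that $F^X=0$. The function $g(y)=\cosh y_1+\cosh y_2$ satisfies $\Delta_\delta g\leq2g$, whence
\[
\E\int_0^t\la F_s^Y,g\ra\dd s\leq e^{(L+2)t}\la Y_0,g\ra\lesssim e^{2L^2}.
\]
On the support of $F^Y$ we have $g\geq ce^{3L^2}$. So $\E\int_0^t|F_s^Y|\dd s\lesssim\delta$, and by independence $\int_0^t\E|\Sigma_3|\dd s\lesssim\delta$.

Suppose now that $D=D'$ is a square. Taking $f=1$ on a large ball in \eqref{semimart} gives $\E\int_0^t(|F^X_s|+|F_s^Y|)\dd s\lesssim1$. By independence, it suffices to show that $\E X_s$ and $\E Y_s$ are $\lesssim\eta$ within distance $3\eta$ of $\partial D$. Consider $m=\E Y$ and the left side $\{y_1=b\}$ of $D$; the other cases are identical. Put $A=2+L\sup m\lesssim1$ and $u=y_1-b+\delta$. At the sites of $D$ we have $\partial_sm\leq\Delta_\delta m+A$. The function $\beta=Au(3\Lambda-u)$ satisfies $\Delta_\delta\beta=-2A$. It is non-negative at the sites adjacent to $D$, and it dominates $Y_0$ in $D$ because $Y_0\le\Lambda u$. By the maximum principle, $m\leq\beta$. Thus $\int_0^t\E|\Sigma_3|\dd s\lesssim\eta$, and \eqref{approxdual} is proved.
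\end{proof}

\begin{lemma}[Large initial densities]\label{large}
Let $D=\R^2$, $|\theta|\le\Lambda$ and $1/\Lambda\leq t\leq\Lambda$, and let $\varphi$ be as in Lemma \ref{duality}. Then \eqref{cauchy} holds for the constant functions $\psi=A$, uniformly in $A\in[0,\infty)$.
\end{lemma}

\begin{proof}
We first show that, for $A'\geq A>0$,
\begin{equation}\label{saturate}
0\leq U^\eps_t(A,\varphi)-U^\eps_t(A',\varphi)\lesssim A^{-1/2}+\eps .
\end{equation}
We may assume $A\geq4L$. Let $s=2/A\leq t/2$. By \eqref{mean}, $\E_{A'}X_s\leq A$. By \eqref{selfdual}, $U^\eps_{t-s}(\cdot,\varphi)$ is convex and non-increasing. The Markov property and Jensen's inequality give $U_t^\eps(A',\varphi)\geq U_{t-s}^\eps(A,\varphi)$. So the difference in \eqref{saturate} is at most $\E_A|\la X_t-X_{t-s},\varphi\ra|$. Apply \eqref{semimart} to $\la X_u,P_{t-u}\varphi\ra$ on $[t-s,t]$ and use the first bound of Lemma \ref{moments}. The last expectation is then $\lesssim\|P_s\varphi-\varphi\|_{L^1}+s+\sqrt s\lesssim\sqrt s+\eps$, which proves \eqref{saturate}.

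Let $\eps\in[\delta^2,\delta]$ and $b=a/(2K)$, with $a,K$ from Lemma \ref{duality}. For $A\leq\delta^{-b}$, that lemma with size $\Lambda+\delta^{-b}$ gives the bound $C\Lambda^K\delta^{a/2}$. By \eqref{saturate}, larger values of $A$ add an error $\lesssim\delta^{b/2}+\delta$. We conclude by chaining.
\end{proof}

\begin{lemma}[Comparison of moments]\label{compmoments}
In the setting of Lemma \ref{duality} or of Lemma \ref{large}, let $f_1,\dots,f_n$ be $\Lambda$-regular and supported in $B(0,\Lambda)$. Then, for all $\eps\le\delta$,
\[
\Big|\E\prod_{i=1}^n\la X_t^\eps,f_i\ra-\E\prod_{i=1}^n\la X_t^\delta,f_i\ra\Big|\leq C\Lambda^K\delta^a .
\]
\end{lemma}

\begin{proof}
We may assume $f_i\geq0$ and, by chaining, $\eps\geq\delta^2$. For $x_i\geq0$ and $h\in(0,1]$,
\[
0\leq\prod x_i-h^{-n}\prod(1-e^{-hx_i})\leq h\Big(\sum x_i\Big)\prod x_i .
\]
Expand the second product into $2^n$ exponentials. By Lemma \ref{moments} and \eqref{cauchy}, the difference of moments is $\lesssim h+h^{-n}\delta^a$. Take $h=\delta^{a/(n+1)}$.
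\end{proof}

\subsection{Estimates uniform in the mesh}
Lemma \ref{compmoments} provides a \emph{transfer principle}. Consider a moment whose test functions are $C\eta^{-3}$-regular and supported in $B(0,\Lambda+1)$. Take $\delta=(\eta/\Lambda)^N$, with $N$ a large constant. Replacing a mesh $\eps<\delta$ by $\delta$ then changes the moment by at most $C\eta$. For meshes $\eps\geq\delta$, we have $L\leq C(\Lambda+\log\frac1\eta)$. So, at the cost of an error $C\eta$, we may replace $L$ by $\Lambda+\log\frac1\eta$ in the bounds of Section \ref{lattice} on such a moment.

\begin{lemma}\label{uniform}
Let $\alpha_0=1/40$. The following bounds hold for all $\eps\in(0,\frac12]$.
\begin{itemize}
\item[i)] Let $|\theta|\leq\Lambda$ and $t\leq\Lambda$, and assume that $X_0\leq\Lambda$ or $t\geq1/\Lambda$. For any $D$ and $x$,
\[
\|X_t(B(x,\eta))\|_p\leq C\eta^2\big(\Lambda+\log(1/\eta)\big)^K.
\]
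For $\alpha\in(0,1)$ and continuous $u\geq0$,
\begin{equation}\label{sobolev}
\E\|uX_t\|_{H^{-\alpha}}^2\leq C_\alpha\Lambda^K\int\sup_{B(x,1)}u^2\,\dd x .
\end{equation}
\item[ii)] Consider a system of size $\Lambda$ and $t\leq\Lambda$. Let $\mu$ be a bounded function whose support lies in $B(0,\Lambda)$, at distance more than $2\eta$ from the complement of $D$. Then
\[
\|\la X_t,\mu-\rho_\eta*\rho_\eta*\mu\ra\|_2\leq C\Lambda^K\eta^{\alpha_0}\|\mu\|_{H^{-\alpha_0}} .
\]
\item[iii)] For $\varphi\in\cT$ and $t\leq T$, one has $\E_\varphi X_t(x)\leq Ce^{-c|x|}$, where $C,c$ depend only on $\varphi$, $\theta$ and $T$.
\end{itemize}
\end{lemma}

\begin{proof}
i) By monotonicity we may take $D=\R^2$ and a constant initial density. By translation we may take $|x|\leq1$. The function $\eta^{-2}\mathbf 1_{B(x,\eta)}$ lies below a $C\eta^{-3}$-regular function with bounded integral. The first bound follows from Lemma \ref{moments} and the transfer principle.

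The kernel of $(1-\Delta)^{-\alpha}$ is at most $C_\alpha|x|^{2\alpha-2}e^{-|x|/2}$. A dyadic decomposition gives, for any non-negative measure $\nu$,
\[
\|\nu\|_{H^{-\alpha}}^2\leq C_\alpha\sum_{n\geq2}4^{-\alpha n}\int\big(4^n\nu(B(x,2^{-n}))\big)^2\dd x ,
\]
and \eqref{sobolev} follows.

ii) Put $\eta_j=2^{-j}\eta$ and $f_j=(\rho_{\eta_{j+1}}+\rho_{\eta_j})*\mu$. Then
\[
\mu-\rho_\eta*\rho_\eta*\mu=\sum_{j\geq0}(\rho_{\eta_{j+1}}-\rho_{\eta_j})*f_j,\qquad\|f_j\|_{L^2}\leq C\eta_j^{-\alpha_0}\|\mu\|_{H^{-\alpha_0}} .
\]
After division by $\|f_j\|_{L^2}$, the $j$-th term is $C\eta_j^{-2}$-regular. By Lemma \ref{replace}-iii) and the transfer principle, its pairing with $X_t$ has $L^2(\P)$ norm at most $C\Lambda^K\eta_j^{1/20}\|f_j\|_{L^2}$. It remains to sum over $j$.

iii) In this part the constants depend on $\varphi$, $\theta$ and $T$. Let $m^\eps=\E_\varphi X_t^\eps$. We have $m^\eps=P_t\varphi+\int_0^tP_{t-s}\E[rX_s-X_s^2]\dd s$. By \eqref{kernel} and Lemma \ref{moments}, $|m^\eps-\rho_\eta*m^\eps|\lesssim\eta+\eps$. Apply Lemma \ref{compmoments} to $\rho_\eta(x-\cdot)$, with $\eta$ a small power of $\delta$ and $\eps\in[\delta^2,\delta]$. After chaining,
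\[
|m^\eps(x)-m^\delta(x)|\leq C(1+|x|)^K\delta^a\qquad\text{for all }\eps\leq\delta .
\]
On the other hand, \eqref{free} and \eqref{kernel} give $m^\eps(x)\leq C\delta^{-T}e^{-c|x|}$ for all $\eps\geq\delta$. The choice $\delta=\frac12e^{-c|x|/(2T)}$ completes the proof.
\end{proof}

\section{Scaling limit and martingale problem}\label{limit}

In this section and the next, $\theta$ is fixed, and constants may depend on $\theta$, the time horizon and the initial and test functions.

\begin{proof}[Proof of Theorem \ref{thlimit}]
Let $\xi_\eps$ be $\eps$-configurations converging to $\mu$ in $\cS$, along any sequence $\eps\to0$. Fix $t>0$ and $\varphi\in\cT$. Let $\chi$ be a smooth cutoff equal to $1$ on $B(0,R)$, and put $\psi=\rho_\eta*\rho_\eta*(\chi\mu)\in\cT$. By \eqref{selfdual} and Lemma \ref{uniform}-ii) and iii),
\begin{align*}
|U_t^\eps(\xi_\eps,\varphi)-U_t^\eps(\psi,\varphi)|&\leq\E_\varphi|\la X_t^\eps,\xi_\eps-\psi\ra|\\
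&\leq C\la\xi_\eps,(1-\chi)e^{-c|\cdot|}\ra+C_R\,\eta^{\alpha_0}\|\chi\xi_\eps\|_{H^{-\alpha_0}}+C\|\rho_\eta*\rho_\eta*(\chi\xi_\eps-\chi\mu)\|_{L^1}.
\end{align*}
The last term tends to $0$ with $\eps$. The other two are small, uniformly in $\eps$, if we choose first $R$ large and then $\eta$ small. By Lemma \ref{duality}, $U_t^\eps(\psi,\varphi)$ converges. Hence $U_t^\eps(\xi_\eps,\varphi)$ converges to a limit $U_t(\mu,\varphi)$ that does not depend on the approximating sequence.

Multiplication by $w^{1/4}$ is a compact operator from $H^{-\alpha/2}$ to $H^{-\alpha}$. So \eqref{sobolev} with $u=w^{3/4}$ shows that the laws of $X^\eps_t$, over all meshes and all initial configurations, are tight in $\cS$. Thus $X_t^\eps$ converges in law to a probability measure $Q_t(\mu,\cdot)$ with Laplace functional $U_t(\mu,\cdot)$.

We have shown that $\E_{\xi_\eps}G(X_t^\eps)\to Q_tG(\mu)$ for $G\in C_b(\cS)$ whenever $\xi_\eps\to\mu$. Every $\mu\in\cS$ is such a limit, since $\cT$ is dense. A diagonal argument then shows that $Q_tG$ is continuous. The Markov property of $X^\eps$ and the extended continuous mapping theorem give $Q_{t+s}=Q_tQ_s$ and, by induction, the convergence of finite-dimensional distributions. Finally, $(\star)$ is the limit of \eqref{selfdual}; Lemma \ref{uniform}-iii) allows us to truncate $\psi$ on the right side.
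\end{proof}

Theorem \ref{thmp} follows from the next two lemmas.

\begin{lemma}[Existence]
As $\eps\to0$, the $\eps$-systems started from $\psi$ are tight in the space of vaguely continuous paths, and every limit point solves \textbf{(MP)}.
\end{lemma}

\begin{proof}
Let $f$ be supported in a ball of radius one, with $\|f\|_{L^2}=1$. Translating $\psi$, we may assume that this ball is contained in $B(0,2)$. Let $\eta\leq t\le T$, $\eta'=\eta/2$ and $\eps\leq\eta^4$. Lemma \ref{replace}-i) gives $\|\la W_\eta(X_t^\eps)-W_{\eta'}(X_t^\eps),f\ra\|_2\lesssim\eta^{1/8}$. The square of this norm is the integral against $f(y)f(y')$ of a combination of moments of order at most four. Their test functions are translates of $\rho_\eta$ and $\rho_{\eta'}$, and the coefficients are $O(\log^2\frac1\eta)$. By the transfer principle, the norm is at most $C\eta^{1/10}$, uniformly in $\eps\leq\eta^4$.

Sum this bound along $\eta,\eta/2,\dots$ down to a scale in $[\eps^{1/4},2\eps^{1/4})$, and use Lemma \ref{replace}-i) at that scale. We get
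\begin{equation}\label{energy}
\|\la W^\eps(X_t^\eps)-W_\eta(X_t^\eps),f\ra\|_2\leq C\eta^{1/10},\qquad\eps\leq\eta^4,\quad\eta\leq t\leq T .
\end{equation}
It follows that $\|\la W^\eps(X_t^\eps),f\ra\|_2\leq C\log^K(2+1/t)$ for all $\eps$. Indeed, with $\eta=t\wedge\frac14$, use \eqref{energy} and Lemma \ref{uniform}-i) if $\eps\leq\eta^4$, and Lemma \ref{moments} otherwise.

Let $f\in C_c^\infty$. The drift in \eqref{semimart} is now bounded in $L^2(\P\otimes\dd t)$. The derivative of the bracket has bounded moments by Lemma \ref{uniform}-i). So the processes $\la X^\eps,f\ra$ are tight in $C([0,T])$, and tightness of $X^\eps$ follows. By Fatou's lemma, a limit point $X$ inherits (M1) from Lemma \ref{uniform}-i) and (M2) from \eqref{energy}.

Let $M_t$ be the expression in (M3). Let $M_t^{(\eta)}$ be the functional of the path obtained by replacing $\wick{X_s^2}$ with $\mathbf 1_{\{s\geq\eta\}}W_\eta(X_s)$. This functional is continuous, and $M_t^{(\eta)}(X^\eps)$ has moments of all orders bounded in $\eps$. If $M^\eps(f)$ is the martingale in \eqref{semimart}, the bounds above give
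\[
\limsup_{\eps\to0}\|M_t^\eps(f)-M_t^{(\eta)}(X^\eps)\|_2+\|M_t-M_t^{(\eta)}(X)\|_2\leq C\eta^{1/10}.
\]
Test the martingale property of $M^\eps_t(f)$ and of $M_t^\eps(f)^2-2\int_0^t\la X^\eps_s,(\Pi_\eps f)^2\ra\dd s$ against bounded continuous functionals of the past. Letting $\eps\to0$ and then $\eta\to0$ gives (M3).
\end{proof}

\begin{lemma}[Uniqueness]
Two solutions of \textbf{(MP)} with the same initial density have the same law.
\end{lemma}

\begin{proof}
Let $X$ be a solution, $t_0\geq0$ and $\varphi\in\cT$. Let $G$ be a bounded functional of $(X_s,s\leq t_0)$. Take $\eta=\delta^{1/4}$ and the independent $\delta$-system $Y$ used in the planar case of Lemma \ref{duality}; here $\lesssim$ hides powers of $\log\frac1\delta$.

By (M3), the function $(s,u)\mapsto\E[GH(X_{t_0+s},Y_u)]$ is absolutely continuous in each variable, with locally integrable partial derivatives. For such a function, the interpolation formula \eqref{interpolation} holds for almost every $t$ \cite[Lemma 4.4.10]{EK}. It now carries the factor $G$, and $\Delta_\eps$, $\Pi_\eps$, $W^\eps(X)$, $F^X$ become $\Delta$, the identity, $\wick{X^2}$, $0$.

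The bounds on $\Sigma_2$ and $\Sigma_3$ used only the moments of $\bar X$ and of its derivatives, which (M1) provides. By \eqref{three} and (M2), the first term of $\Sigma_1$ is $\lesssim\eta^{a/2}+\eta^{1/2}$ in $L^1(\P)$ when $t_0+s\geq\sqrt\eta$. At earlier times it is $\lesssim\log^K(2+1/s)$. For the second term, let $J=\rho_\eta*W^\delta(Y)-W_\eta(Y)$ and write
\[
\la X,J\ra=\la\rho_{\eta^2}*X,J\ra+\la X,J-\rho_{\eta^2}*J\ra .
\]
The first part is bounded as before, by Lemma \ref{replace}-ii) and (M1). The second is $\lesssim\eta$ in $L^1(\P)$ by independence, since $\|\nabla J(y)\|_1\lesssim\eta^{-1}$.

The resulting bound is a positive power of $\delta$, and it extends to every $t$ by continuity. Hence
\[
\E\big[Ge^{-\la X_{t_0+t},\varphi\ra}\big]=\lim_{\delta\to0}\E\big[G\,h_\delta(X_{t_0})\big],\qquad h_\delta(\mu):=\E e^{-\la\mu,\rho_\eta*Y_t\ra}.
\]
The functions $h_\delta$ do not depend on the solution. By induction, they determine its finite-dimensional distributions.
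\end{proof}

\section{Infinity as an entrance boundary}\label{entrance}

This section proves Theorem \ref{thentrance}. Let $U_t(\infty,\varphi)$ and $U_t^\eps(\infty,\varphi)$ be the decreasing limits of $U_t(A,\varphi)$ and $U_t^\eps(A,\varphi)$ as $A\to\infty$. By \eqref{selfdual}, $U_t^\eps(\infty,\varphi)=\P_\varphi(X_t^\eps=0)$. Under the assumptions of Lemma \ref{large},
\begin{equation}\label{cauchyinf}
|U_t(\infty,\varphi)-U_t^\delta(\infty,\varphi)|\leq C\Lambda^K\delta^a .
\end{equation}
By Lemma \ref{uniform}-i), the constant $\E_AX^\eps_u(x)$ is bounded uniformly in $A$ and $\eps$ when $u$ stays in a compact subset of $(0,\infty)$. For such $u$, the Markov property and \eqref{selfdual} give
\begin{equation}\label{massbound}
1-U^\eps_{s+u}(\infty,\varphi)=\sup_A\E_\varphi\big[1-U^\eps_u(A,X^\eps_s)\big]\leq C\,\E_\varphi|X^\eps_s|,\qquad s\geq0 .
\end{equation}

\begin{lemma}[Entrance law]
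The limits $\nu_t$ exist and satisfy $\nu_tQ_s=\nu_{t+s}$, \eqref{entrancedual} and Theorem \ref{thentrance}-i).
\end{lemma}

\begin{proof}
We saw in the proof of Theorem \ref{thlimit} that the laws $Q_t(\mu,\cdot)$, $\mu\in\cS$, are tight. The Laplace functionals of $Q_t(A,\cdot)$ are monotone in $A$, so these laws converge. Since $Q_s$ preserves $C_b(\cS)$, we get $\nu_tQ_s=\nu_{t+s}$. Letting $\psi=A\to\infty$ in $(\star)$ gives \eqref{entrancedual}.

Translation invariance follows from the invariance of the $\eps$-systems under $\eps\Z^2$. The stochastic order is preserved by weak limits. Therefore $Q_t(\psi,\cdot)\leq Q_t(A,\cdot)\leq\nu_t$ for $\psi\in\cT$ and $A\geq\sup\psi$. The domination by $\nu_t$ extends to all $\mu\in\cS$ by density.
\end{proof}

\begin{lemma}[Speed]
For $\varphi\in\cT$, $U_t(\infty,t\varphi)\to e^{-|\varphi|}$ as $t\to0$. Hence Theorem \ref{thentrance}-ii) holds.
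\end{lemma}

\begin{proof}
By \eqref{cauchyinf} with $\Lambda=1/t$, we may replace $U_t$ by $U_t^\delta$, where $\delta=t^N$ and $N$ is large. Then $r=O(\log\frac1t)$. Jensen's inequality and \eqref{mean} give $\liminf U_t^\delta(\infty,t\varphi)\geq e^{-|\varphi|}$.

Let $Y$ be the $\delta$-system started from $t\varphi$. Fix $A>0$ and set $u_s=(t/A+t-s)^{-1}$. Since $u'=u^2$,
\[
\frac{\dd}{\dd s}\E e^{-u_s|Y_s|}=u_s\,\E\big[(\la Y_s^2,1\ra-r|Y_s|)\,e^{-u_s|Y_s|}\big].
\]
For $s\le t$, \eqref{free} gives $\E|Y_s|\leq Ct$ and $\E\la Y_s^2,1\ra\leq Ct\log\frac1t$. The derivative is thus $O(A\log\frac1t)$, and its integral over $[0,t]$ tends to $0$. Therefore
\[
U_t^\delta(\infty,t\varphi)\leq\E e^{-u_t|Y_t|}=e^{-|\varphi|A/(A+1)}+o(1).
\]
We conclude by letting $A\to\infty$.
\end{proof}

The next proof rests on the fact that quadratic absorption destroys a point mass in the plane, a phenomenon found by Brezis and Friedman \cite{BF}.

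\begin{lemma}[Singularity]
Theorem \ref{thentrance}-iii) holds.
\end{lemma}

\begin{proof}
By domination it suffices to treat $\nu_t$. For any Radon measure $\mu$, the functions $\rho_\eta*\mu$ converge almost everywhere to the density of its absolutely continuous part. By Fubini's theorem, it is enough to show that $U_t(\infty,\rho_\eta(x-\cdot))\to1$ as $\eta\to0$, for each $x$.

Let $\delta=\eta^N$ with $N$ large, and let $m_s$ be the mean at time $s$ of the $\delta$-system started from $\rho_\eta(x-\cdot)$. By \eqref{cauchyinf} and \eqref{massbound}, it suffices to prove that $|m_\eta|\to0$. We have $|m_0|=1$ and
\[
\frac{\dd}{\dd s}\big(e^{-rs}|m_s|\big)\leq-e^{-rs}\|m_s\|_{L^2}^2 ,
\]
and $e^{rs}\to1$ uniformly in $s\leq\eta$. Suppose that $|m_\eta|\geq3\kappa>0$ along a sequence $\eta\to0$. Then, eventually, $|m_s|\geq2\kappa$ for all $s\leq\eta$. By \eqref{free} and \eqref{kernel}, there is $R$ such that $m_s$ has mass at most $\kappa$ outside $B(x,R\sqrt s)$ for $s\in[\eta^2,\eta]$. So $\|m_s\|_{L^2}^2\geq\kappa^2/(\pi R^2s)$ on this interval. The integral of this lower bound tends to infinity, which contradicts $|m_0|=1$.
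\end{proof}

\section{Long-term behaviour}\label{longterm}

The error in \eqref{cauchy} is polynomial in $|\theta|$, whereas $C_\delta$ is only logarithmic in $\delta$. For large $|\theta|$ we can therefore choose a mesh $\delta$ that approximates all finer meshes and for which $\theta$ dominates $C_\delta$. In the two proofs below, constants do not depend on $\theta$.

\begin{lemma}[Extinction]\label{extinction}
There are $\theta_-\in\R$ and $\eps_0,t_0>0$ such that, for $\theta=\theta_-$ and $\eps\leq\eps_0$, one has $\E_\xi|X_{t_0}^\eps|\leq|\xi|/2$ for every $\eps$-configuration $\xi$.
\end{lemma}

\begin{proof}
Let $\theta\leq0$ and $t\leq1$, so that $\Gamma:=e^{2r^+t}\leq C\eps^{-t}$. Fix $\varphi\in\cT$ with $\varphi\leq1$ and $|\varphi|=1$. For constants $h,h'\in(0,1]$, put
\[
m^\eps(h)=\E_hX_t^\eps(0)=\E_h\la X_t^\eps,\varphi\ra,\qquad
\chi^\eps=\limsup_{h\to0}\frac{m^\eps(h)}h,\qquad
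q(h,h')=\frac{1-U_t^\eps(h,h'\varphi)}{hh'} .
\]
By \eqref{selfdual}, $\E_\xi[1-e^{-h|X^\eps_t|}]\leq m^\eps(h)|\xi|$. Hence $\E_\xi|X_t^\eps|\leq\chi^\eps|\xi|$, and we must bound $\chi^\eps$.

Apply the inequality $0\leq x-(1-e^{-x})\leq x^2/2$ and \eqref{free} to each side of \eqref{selfdual}. This gives
\[
0\leq\frac{m^\eps(h)}h-q(h,h')\leq2\Gamma h',\qquad
0\leq\frac{\E_{h'\varphi}|X_t^\eps|}{h'}-q(h,h')\leq2\Gamma h .
\]
For $h\leq h'$, the second estimate gives $|q(h,h')-q(h',h')|\leq2\Gamma h'$. The first then gives $|\chi^\eps-m^\eps(h')/h'|\leq4\Gamma h'$.

Let $a\le1$ be the exponent of Lemma \ref{compmoments} for $n=1$. For $\eps\in[\delta^2,\delta]$ and any large $\Lambda\ge|\theta|$,
\[
|\chi^\eps-\chi^\delta|\leq Ch'\delta^{-2t}+C\Lambda^K\delta^a/h' .
\]
Take $h'=\delta^{a/2}$ and $t=t_0:=a/8$. After chaining, $|\chi^\eps-\chi^\delta|\leq C\Lambda^K\delta^{a/8}$ for all $\eps\leq\delta$. Now let $\Lambda=-\theta=\log\frac1\delta$. As $\delta\to0$, this error tends to $0$, and so does $\chi^\delta\leq e^{(\theta+C_\delta)t_0}$. For one small $\delta=\eps_0$, we thus have $\chi^\eps\leq\frac12$ for all $\eps\leq\eps_0$.
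\end{proof}

For survival we use the following fact on oriented percolation \cite[Theorem 4.2]{Durrett}. Let the sites $(i,n)\in\Z\times\Z_+$ with $i+n$ even be randomly open or closed. Suppose that, for every $k$, any $k$ sites at mutual $\ell^\infty$-distance greater than $7$ are all closed with probability at most $q_0^k$. If $q_0$ is a small enough absolute constant, then the probability that an open path with steps $(\pm1,1)$ joins row $0$ to $(0,2n)$ has lower limit at least $19/20$ as $n\to\infty$.

\begin{lemma}[Survival]\label{survival}
There are $\theta_+\in\R$, $\eps_0>0$ and $\varphi_*\in\cT$ such that, for $\theta=\theta_+$ and $\eps\leq\eps_0$, one has $\P_{\varphi_*}(X_s^\eps\neq0)\geq\frac12$ for all $s$.
\end{lemma}

\begin{proof}
Let $T\ge1$ be a constant to be chosen. For large $\theta$, set
\[
t=T/\theta,\qquad\lambda=\theta^{3/4},\qquad\delta=e^{-\sqrt\theta}.
\]
Fix a smooth non-zero $\varphi$ with $0\leq\varphi\leq1$, supported in $[-\frac12,\frac12]^2$. For $i\in\Z$, let $x_i=(i\sqrt t,0)$ and $\varphi_i(x)=\varphi((x-x_i)/\sqrt t)$. Let $D_i$ be the open square of side $7\sqrt t$ centred at $x_i$. Below, $o(1)$ refers to $\theta\to\infty$ with $T$ fixed. It is uniform in $\eps\leq\delta$, in $i$ and in the initial configuration.

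By \eqref{sobolev} with $\Lambda=\theta^2$, there is a constant $N_0$ such that $\P(\|\varphi_iX_t\|_{H^{-\alpha_0}}>\theta^{N_0})=o(1)$ for the $\eps$-system in any domain. Call a configuration \emph{good at $i$} if it dominates a configuration $\xi$ such that
\begin{equation}\label{good}
\la\xi,\varphi_i\ra\geq1/\lambda\qquad\text{and}\qquad\|\varphi_i\xi\|_{H^{-\alpha_0}}\leq\theta^{N_0}.
\end{equation}

\emph{Step 1: reduction to the mesh $\delta$.} Let $X$ be the $\eps$-system in $D_i$, started from a configuration $\xi$ satisfying \eqref{good}, and let $j=i\pm1$. After a translation in $\eps\Z^2$ we may assume $|x_i|\le1$. Let $Y^\eps$ be the $\eps$-system in $D_i$ started from $\lambda\varphi_j$; it has size $\theta^2$. With $\mu=\varphi_i\xi$, Markov's inequality and \eqref{selfdual} give
\[
\P\big(\la X_t,\varphi_j\ra<1/\lambda\big)\leq e\,\E e^{-\lambda\la X_t,\varphi_j\ra}\leq e\,\E e^{-\la Y_t^\eps,\mu\ra}.
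\]
Take $\eta=\theta^{-N}$ with $N$ large. By Lemma \ref{uniform}-ii), replacing $\mu$ by $\rho_\eta*\rho_\eta*\mu$ costs $o(1)$. The measure $\rho_\eta*\mu$ has mass at least $1/\lambda$. By Jensen's inequality,
\[
\E e^{-\la Y_t^\eps,\mu\ra}\leq\sup_{x\in\operatorname{supp}(\rho_\eta*\mu)}\E e^{-\rho_\eta*Y_t^\eps(x)/\lambda}+o(1).
\]
Since $\delta$ is smaller than any power of $1/\theta$, Lemma \ref{duality} allows us to replace $Y^\eps$ by $Y^\delta$ on the right side, again at a cost $o(1)$. A second use of Jensen's inequality yields
\begin{equation}\label{step1}
\P\big(\la X_t,\varphi_j\ra<1/\lambda\big)\leq e\sup_{|x-x_i|\leq\sqrt t}\E e^{-Y_t^\delta(x)/\lambda}+o(1).
\end{equation}

\emph{Step 2: the $\delta$-system is almost deterministic.} For the mesh $\delta$ we have $r=\theta+O(\sqrt\theta)$, so $rt\to T$. Let $P^i$ be the random walk semigroup killed outside $D_i$. Then
\[
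Y_t^\delta(x)=\lambda e^{rt}P^i_t\varphi_j(x)-\int_0^te^{r(t-s)}P^i_{t-s}\big((Y_s^\delta)^2\big)(x)\,\dd s+\text{a stochastic integral}.
\]
By \eqref{free}, $\E Y^\delta_s(z)\le C_T\lambda$ and $\E Y_s^\delta(z)^2\leq C_T\lambda(\lambda+\sqrt\theta)$ for $s\le t$. The time integral therefore has mean at most $C_Tt\lambda^2=o(\lambda)$. By \eqref{kernel}, the stochastic integral has variance at most $C_T\lambda\sqrt\theta=o(\lambda^2)$.

As $\delta/\sqrt t\to0$, Donsker's theorem and Brownian scaling give $P^i_t\varphi_j(x)\geq c_0$ for $|x-x_i|\leq\sqrt t$ and large $\theta$. The constant $c_0>0$ does not depend on $T$. So the right side of \eqref{step1} is at most $\exp(1-c_0e^T)+o(1)$. We now fix $T$ large and then $\theta=\theta_+$ large, and put $\eps_0=\delta$. For all $\eps\leq\eps_0$, the system in $D_i$ started from a configuration good at $i$ is then, at time $t$, good at both $i-1$ and $i+1$ with probability at least $1-q_0$.

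\emph{Step 3: percolation.} Let $X$ be the planar $\eps$-system started from the constant $\theta$. For $N_0\geq1$ and $\theta$ large, this configuration is good at every $i$. Run the system in $D_i$ on $[nt,(n+1)t]$, from $X_{nt}$ and with the same Brownian motions as $X$. Declare $(i,n)$ closed if $X_{nt}$ is good at $i$ but the final state of this auxiliary system is not good at both $i\pm1$.

Given the past up to time $nt$, sites of row $n$ at mutual distance greater than $7$ use disjoint families of Brownian motions. They are thus conditionally independent, and each is closed with conditional probability at most $q_0$. Conditioning row by row verifies the percolation hypothesis.

The system $X$ dominates the auxiliary ones, so an open path from row $0$ to $(0,2n)$ forces $\la X_{2nt},\varphi_0\ra\geq1/\lambda$. With $\varphi_*=\lambda\varphi_0$,
\[
\liminf_{n\to\infty}\P_{\varphi_*}(X^\eps_{2nt}\neq0)\geq\liminf_{n\to\infty}\big(1-U_{2nt}^\eps(\theta,\varphi_*)\big)\geq\tfrac{19}{20}(1-e^{-1})>\tfrac12 .
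\]
The lemma follows because $\P_{\varphi_*}(X_s^\eps\neq0)$ is non-increasing in $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thphase}]
The laws $\nu_t=\nu_{t-1}Q_1$, $t>1$, are tight. Since $0$ is absorbing, \eqref{entrancedual} shows that their Laplace functionals are monotone in $t$. So they converge to a law $\nu_\infty$, which is translation invariant. It is stationary because $Q_s$ preserves $C_b(\cS)$. Moreover
\[
\lim_{t\to\infty}\P_\varphi(X_t\neq0)=\int\big(1-e^{-\la\mu,\varphi\ra}\big)\nu_\infty(\dd\mu).
\]
For $\varphi\ne0$, translation invariance shows that this quantity is positive exactly when $\nu_\infty\neq\delta_0$. It is non-decreasing in $\theta$, by monotonicity on the lattice and \eqref{cauchyinf}.

For $\theta=\theta_-$, Lemma \ref{extinction} and \eqref{massbound} give $1-U^\eps_{nt_0+1}(\infty,\varphi)\leq C2^{-n}|\varphi|$. For $\theta=\theta_+$, Lemma \ref{survival} gives $1-U_s^\eps(\infty,\varphi_*)\geq\frac12$ for all $s$. Both bounds are uniform in small $\eps$, so they pass to the limit by \eqref{cauchyinf}. Hence $\theta_c:=\inf\{\theta:\nu_\infty\neq\delta_0\}$ lies in $[\theta_-,\theta_+]$.
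\end{proof}

\begin{proof}[Proof of Corollary \ref{corcrit}]
Let $\eps=\sqrt g$. The process $X_t(\eps i)=2\sigma^{-2}Z_{t/g}(i)$ solves \eqref{system} with $r=\gamma/g$. For small $\eps$, the two bounds in the previous proof give $\theta_-\leq\gamma_c/g-C_\eps\leq\theta_+$. Finally, $C_\eps=\frac1{4\pi}\log\frac1g+O(1)$.
\end{proof}

\section{Appendix}

\begin{lemma}
The bounds \eqref{kernel} hold.
\end{lemma}

\begin{proof}
Let $\pi_u$ be the law at time $u$ of the walk on $\Z$ that jumps at rate one in each direction. If the cells of $x$ and $z$ differ by $\eps(j_1,j_2)$, then $p_s(x,z)=\eps^{-2}\pi_u(j_1)\pi_u(j_2)$ with $u=s/\eps^2$. In the formula
\[
\pi_u(j)=\frac1{2\pi}\int_{-\pi}^\pi e^{-\mathrm ij\zeta+2u(\cos\zeta-1)}\dd\zeta ,
\]
shift the contour by $\pm\mathrm i/(1+\sqrt u)$. This gives $\pi_u(j)\leq C(1+\sqrt u)^{-1}e^{-|j|/(1+\sqrt u)}$, and the first bound follows. Since $\pi_u$ is symmetric and unimodal, $\sum_j|\pi_u(j+1)-\pi_u(j)|=2\pi_u(0)\leq C/\sqrt u$. Summing along a lattice path from $x$ to $x'$ gives the second bound.
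\end{proof}

\begin{lemma}\label{potential}
The identity \eqref{constant} holds, uniformly in $y$.
\end{lemma}

\begin{proof}
By the semigroup property,
\[
2\int_0^\infty b_s\,\dd s=\iint\rho_\eta(y-x)\rho_\eta(y-x')\int_0^\infty\big(p_s(0,0)-p_s(x,x')\big)\dd s\,\dd x\,\dd x' .
\]
The walk jumps at total rate $4\eps^{-2}$. So the inner integral equals $\frac14\mathfrak a(j)$, where $\eps j$ is the difference between the centres of the cells of $x$ and $x'$, and $\mathfrak a$ is the potential kernel of simple random walk on $\Z^2$. We have $\mathfrak a(0)=0$ and, by \cite[Theorem 4.4.4]{LL},
\[
\mathfrak a(j)=\frac2\pi\log|j|+\frac{2\gamma_{\mathrm E}+\log8}\pi+O(|j|^{-2}).
\]
The inner integral is therefore $C_\eps-\frac1{2\pi}\log\frac1{|x-x'|}+O(\eps/|x-x'|)$. This remains true for $|x-x'|\leq4\eps$, where the error is $O(1+\log\frac{4\eps}{|x-x'|})$. Integrating in $x$ and $x'$ gives \eqref{constant}.
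\end{proof}

\end{document}
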